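# Temporal separation costs exactly one exponential

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gabbay's separation theorem rewrites every temporal formula as a Boolean combination of formulas about the past, the present and the future. We show that its cost is singly exponential. Over all Dedekind-complete time flows, a formula with $n$ subformulas has a separated equivalent with $2^{O(n)}$ subformulas, and this is optimal. Written without sharing, the separated formula has length $2^{O(n^2)}$. We obtain the same optimal size bound for eliminating past operators, for translating LTL on finite words into pure-past LTL, for the Lichtenstein–Pnueli–Zuck normal form, and for separating Metric Temporal Logic.

## 1. Introduction

The separation theorem [8, 9, 10] is a main tool for proving expressive completeness. It implies Kamp's theorem [13], and it shows that past operators can be eliminated from LTL. Hunter, Ouaknine and Worrell [12] proved a metric version and used it to show that Metric Temporal Logic (MTL) is expressively complete.

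The cost of separation has remained open; see the survey of Hodkinson and Reynolds [11]. The best previous results known to me are as follows.

* **Separation.** The classical rewriting procedures have only non-elementary upper bounds. Oliveira and Rasga [18] obtain a doubly exponential bound for a fragment over discrete time. I know of no elementary bound over the reals or for MTL.
* **Eliminating the past.** Laroussinie, Markey and Schnoebelen [14, 17] proved an exponential lower bound. The known elementary translations pass through counter-free automata [4, 16], and their bounds are at least triply exponential.
* **Translating future formulas into past formulas on finite words.** The lower bound is exponential [2] and the best upper bound is triply exponential [3, 5]. A singly exponential bound is known for the fragments LTL[X,F] and LTL[X,G] [3].
* **The Lichtenstein–Pnueli–Zuck normal form** [15]. The classical construction is non-elementary, and the elementary alternatives are at least doubly exponential (see [6, 19]). Esparza, Rubio and Sickert [6] obtain a singly exponential bound for a different, future-only normal form.

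We show that each of these problems has size complexity $2^{\Theta(n)}$.

The method is to compute with expressions that denote *words*. We start with an expression for the future of the current point. We then annotate its letters with the truth values of the subformulas, one subformula at a time. Each step at most triples the number of terms, and formulas built at earlier steps are never rewritten. The proof does not assume the separation theorem.

## 2. Definitions and results

A *model* is a Dedekind-complete linear order whose points are labelled by sets of atoms. Examples are finite words, $\omega$-words, and arbitrary labellings of $\mathbb Z$ or $\mathbb R$. Formulas are built from atoms, $\top$, $\bot$, Boolean connectives and the strict operators $\mathsf U$ and $\mathsf S$:

* $\alpha\,\mathsf U\,\beta$ holds at $x$ if $\beta$ holds at some $y>x$ and $\alpha$ holds throughout $(x,y)$;
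* $\alpha\,\mathsf S\,\beta$ is the mirror image.

Put $\Diamond\alpha=\top\,\mathsf U\,\alpha$, $\Diamond^-\alpha=\top\,\mathsf S\,\alpha$ and $\Box\alpha=\neg\Diamond\neg\alpha$. The formula $K^-\alpha=\neg(\neg\alpha\,\mathsf S\,\top)$ holds at $y$ if, for every $x<y$, $\alpha$ holds somewhere in $(x,y)$. Its mirror image is $K^+$. We identify truth values with bits.

A *guard* is a formula whose only temporal operators are $\mathsf U$ and $K^-$. A *future formula* is a Boolean combination of formulas $\alpha\,\mathsf U\,\beta$ with $\alpha,\beta$ guards. Its value at $x$ depends only on the part of the model strictly after $x$. *Past formulas* are the mirror images.

A formula is *separated* if it is a Boolean combination of atoms, future formulas and past formulas. This is the standard syntactic notion ([10]; see [12, Theorem 4]).

The *size* of a formula is its number of distinct subformulas. Its *length* is the number of nodes in its syntax tree. Algorithms represent formulas with sharing.

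**Theorem 1.** Let $\varphi$ have size $n$, length $\ell$, and $k\ge1$ distinct subformulas headed by $\mathsf U$ or $\mathsf S$. There is a separated formula, equivalent to $\varphi$ at every point of every model, with

$$\text{size } n\,2^{O(k)},\qquad \text{length } \ell\,2^{O(k^2)},\qquad \text{temporal nesting depth } O(k).$$

It can be computed in time $n^{O(1)}2^{O(k)}$.

Call a formula *$\mathsf U$-only* if it contains no $\mathsf S$, and *$\mathsf S$-only* if it contains no $\mathsf U$. A finite word or $\omega$-word satisfies a formula if its first position does.

**Theorem 2.** From a formula $\varphi$ of size $n$ one can compute each of the following in time $2^{O(n)}$. Each has size $2^{O(n)}$ and length $2^{O(n^2)}$.

* **(a)** A $\mathsf U$-only formula satisfied by the same finite words and $\omega$-words as $\varphi$.
* **(b)** An $\mathsf S$-only formula $\varphi^\triangleleft$ that holds at the last position of a finite word exactly when the word satisfies $\varphi$.
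* **(c)** A formula $\bigwedge_i(\Box\Diamond\alpha_i\vee\Diamond\Box\beta_i)$, with all $\alpha_i,\beta_i$ $\mathsf S$-only, satisfied by the same $\omega$-words as $\varphi$.
* **(d)** If $\varphi$ defines a safety property, an $\mathsf S$-only formula that holds at every position of an $\omega$-word exactly when the word satisfies $\varphi$.

The usual next, previous and non-strict operators are interdefinable with ours over these words, so Theorem 2 also holds in the usual syntax of LTL.

MTL is interpreted over $\mathbb R$. Its operators $\mathsf U_I$ and $\mathsf S_I$ require the distance to the witness to lie in an interval $I\subseteq(0,\infty)$ with rational or infinite endpoints. A formula is *bounded* if all its intervals are bounded. Write $X^d\alpha$ for the MTL formula saying that $\alpha$ holds at $x+d$.

Following [12], the *past reach* $\mathit{pr}$ is $0$ on atoms and constants, takes maxima over Boolean connectives, and satisfies

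$$\mathit{pr}(\alpha\,\mathsf S_I\,\beta)=\sup I+\max(\mathit{pr}\,\alpha,\mathit{pr}\,\beta),\qquad \mathit{pr}(\alpha\,\mathsf U_I\,\beta)=\max(\mathit{pr}\,\alpha,\mathit{pr}\,\beta-\inf I).$$

The future reach $\mathit{fr}$ is the mirror image. An MTL formula is *metrically separated* if it is a Boolean combination of:

* bounded formulas;
* formulas $X^N\alpha$ with $\mathit{pr}\,\alpha<N-1$;
* formulas $X^{-N}\alpha$ with $\mathit{fr}\,\alpha<N-1$.

This is the normal form of [12, Theorem 6].

**Theorem 3.** Let $\varphi$ be an MTL formula of size $n$ whose finite constants are at most $B$, where $B\geq1$. It has a metrically separated equivalent of size $2^{O(n)}$, in which all new constants are integers at most $B\,2^{O(n)}$.

**Theorem 4.** Size $2^{\Omega(n)}$ is necessary in Theorem 1 (over each of $\mathbb N$, $\mathbb Z$ and $\mathbb R$), in each part of Theorem 2, and in Theorem 3.

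Theorems 1–3 are the new results. Theorem 4 adapts the known argument of [7, 14] and is included for completeness.

Some ingredients have precedents. Viewing Since as a one-bit memory that is either kept or reset goes back to cascade decompositions [16]. Locating an event by the reset that precedes it is the idea behind Gabbay's elimination rules. Our expressions resemble the registers of streaming string transducers [1].

## 3. Heads and tails of words

In Sections 3–5, a *word* is any labelled linear order, possibly empty, taken up to isomorphism. Words can be concatenated, and summed along any linear order. The parts of $w$ before and after a position $z$ are $w_{<z}$ and $w_{>z}$.

Fix two properties $p,q$ of letters. Define four *tests* on words:

* $\mathrm{All}(w)$: every letter satisfies $p$.
* $\mathrm{Neu}(w)$: every letter satisfies $p\wedge\neg q$. We then call $w$ *neutral*.
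* $\mathrm{Unt}(w)$: some letter satisfies $q$, and all earlier letters satisfy $p$.
* $\mathrm{Sin}(w)$: some letter satisfies $q$, and all later letters satisfy $p$.

For a bit $b$, put

$$f(w,b)=\mathrm{Unt}(w)\vee(\mathrm{All}(w)\wedge b),\qquad g(w,b)=\mathrm{Sin}(w)\vee(\mathrm{All}(w)\wedge b).$$

Directly from the definitions,

$$f(ww',b)=f(w,f(w',b)),\qquad \mathrm{Sin}(ww')=g(w',\mathrm{Sin}(w)).\tag{1}$$

A non-neutral word satisfying $\mathrm{All}$ contains a $q$-letter, so it satisfies $\mathrm{Sin}$. Hence

$$g(w,b)=\begin{cases}b&\text{if $w$ is neutral,}\\ \mathrm{Sin}(w)&\text{otherwise.}\end{cases}\tag{2}$$

The *head* of $w$ is the initial segment of positions $z$ for which $w_{<z}$ is neutral. The remaining positions form the *tail*. We define three operations that append a bit to letters:

* $V_b(w)$ is $w$, with $f(w_{>z},b)$ appended at each position $z$.
* $H_b(w)$ is the head of $w$, with $b$ appended at each position.
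* $T(w)$ is the tail of $w$, with $\mathrm{Sin}(w_{<z})$ appended at each position $z$.

By (2), the concatenation $H_b(w)\,T(w)$ is $w$ with $g(w_{<z},b)$ appended at each $z$. Equations (1) and (2) also give the following.

**Lemma 5.** Let $w=w'w''w'''$.

1. The tail of $w''$ lies in the tail of $w$, and receives the same bits in $T(w'')$ as in $T(w)$.
2. If $w'$ is neutral, the head of $w''$ lies in the head of $w$.
3. If $w'$ is not neutral, the head of $w''$ lies in the tail of $w$, and all its positions receive the bit $\mathrm{Sin}(w')$ in $T(w)$.

## 4. Expressions that denote words

Let $\Gamma_j$ be the alphabet of pairs $(a,v)$, where $a$ is a set of atoms and $v\in\{0,1\}^j$. The *terms* $t$ and *lists* $L$ of level $j$ are given by

$$t::=\langle v\rangle\ \mid\ \Sigma_\alpha L,\qquad L::=(\gamma_1?t_1)\cdots(\gamma_m?t_m).$$

Here $v\in\{0,1\}^j$, the formulas $\alpha,\gamma_i$ are guards, and $m\ge0$ is the *width* of the list. Terms and lists are both called *expressions*.

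At a point $x$ of a model $M$, an expression $e$ denotes a word $[\![e]\!]_x$ over $\Gamma_j$:

* $[\![\langle v\rangle]\!]_x$ is the single letter $(M(x),v)$.
* $[\![L]\!]_x$ is the concatenation, in order, of those $[\![t_i]\!]_x$ for which $\gamma_i$ holds at $x$.
* $[\![\Sigma_\alpha L]\!]_x=\sum_{y\in Y_\alpha(x)}[\![L]\!]_y$, where $Y_\alpha(x)=\{y>x:\alpha\text{ holds throughout }(x,y)\}$.

Guards are always evaluated in the original model $M$.

We use three abbreviations. The list $\gamma?L$ is obtained by conjoining $\gamma$ to the guard of each entry of $L$. The lists $L_{<i}$ and $L_{>i}$ consist of the entries before and after entry $i$. Given terms $t_0,t_1$ and a guard $\beta$, we write $t_\beta$ for the list $(\neg\beta?t_0)(\beta?t_1)$.

Let $u=\Sigma_\alpha L$ and $y\in Y_\alpha(x)$. The elements of $Y_\alpha(x)$ above $y$ form $Y_\alpha(y)$ if $\alpha$ holds at $y$. Otherwise there are none. Therefore

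$$\text{the part of }[\![u]\!]_x\text{ after the summand }[\![L]\!]_y\text{ is }[\![\alpha?u]\!]_y.\tag{3}$$

Now let $p,q$ be Boolean combinations of the atoms and the $j$ extra bits. Write $p[v],q[v]$ for the propositional formulas obtained by fixing those bits to $v$.

**Lemma 6.** For every expression $e$, each of the four tests on $[\![e]\!]_x$ is expressed by a guard evaluated at $x$. If $e$ is a sum, these guards are future formulas.

*Proof.* We give the guards the same names as the tests. For a letter, set

$$\mathrm{All}\langle v\rangle=p[v],\qquad \mathrm{Neu}\langle v\rangle=p[v]\wedge\neg q[v],\qquad \mathrm{Unt}\langle v\rangle=\mathrm{Sin}\langle v\rangle=q[v].$$

For a list, set

$$\begin{aligned}
\mathrm{All}(L)&=\bigwedge_i(\neg\gamma_i\vee\mathrm{All}(t_i)),&
\mathrm{Unt}(L)&=\bigvee_i(\gamma_i\wedge\mathrm{Unt}(t_i)\wedge\mathrm{All}(L_{<i})),\\
\mathrm{Neu}(L)&=\bigwedge_i(\neg\gamma_i\vee\mathrm{Neu}(t_i)),&
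\mathrm{Sin}(L)&=\bigvee_i(\gamma_i\wedge\mathrm{Sin}(t_i)\wedge\mathrm{All}(L_{>i})).
\end{aligned}$$

For $u=\Sigma_\alpha L$, set

$$\begin{aligned}
\mathrm{All}(u)&=\neg(\alpha\,\mathsf U\,\neg\mathrm{All}(L)),&
\mathrm{Unt}(u)&=(\alpha\wedge\mathrm{All}(L))\,\mathsf U\,\mathrm{Unt}(L),\\
\mathrm{Neu}(u)&=\neg(\alpha\,\mathsf U\,\neg\mathrm{Neu}(L)),&
\mathrm{Sin}(u)&=\alpha\,\mathsf U\,\big(\mathrm{Sin}(L)\wedge(\neg\alpha\vee\mathrm{All}(u))\big).
\end{aligned}$$

Correctness follows by structural induction, using (3) for the last formula. ∎

Consequently $f(e,\beta)$ and $g(e,\beta)$ are guards, for every expression $e$ and guard $\beta$.

The next lemma is the core of the paper.

**Lemma 7.** For each level-$j$ term $t$ and bit $b$, there are level-$(j+1)$ terms $V_bt$, $H_bt$ and $Tt$ that denote, at every point $x$ of every model, the words $V_b([\![t]\!]_x)$, $H_b([\![t]\!]_x)$ and $T([\![t]\!]_x)$. The same holds for lists, where $b$ may also be given by a guard $\beta$ evaluated at $x$.

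*Proof.* We use structural induction.

**Letters.** Put $V_b\langle v\rangle=H_b\langle v\rangle=\langle vb\rangle$. Let $T\langle v\rangle$ be $\Sigma_\top$ applied to the empty list.

**Lists.** With $\prod$ denoting concatenation, put

$$\begin{aligned}
V_\beta L&=\prod_i\ \gamma_i\,?\,V_{f(L_{>i},\beta)}t_i,\\
H_\beta L&=\prod_i\ (\gamma_i\wedge\mathrm{Neu}(L_{<i}))\,?\,H_\beta t_i,\\
TL&=\prod_i\ \big[(\gamma_i\wedge\neg\mathrm{Neu}(L_{<i}))\,?\,H_{\mathrm{Sin}(L_{<i})}t_i\big]\ \big[\gamma_i\,?\,Tt_i\big].
\end{aligned}\tag{4}$$

A guard subscript on a term is the two-entry abbreviation introduced above, so it creates no further terms. Correctness follows from (1) and Lemma 5.

**Sums.** Let $u=\Sigma_\alpha L$. Put

$$V_bu=\Sigma_\alpha\,V_{f(\alpha?u,\,b)}L,\qquad H_bu=\Sigma_{\alpha\wedge\mathrm{Neu}(L)}\,H_bL.\tag{5}$$

The first is correct by (1) and (3). The second is correct because the head of a sum consists of the heads of those summands whose predecessors are all neutral.

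For the tail, define the guards

$$\kappa=K^-\neg\mathrm{Neu}(L),\qquad \lambda=\neg K^-\neg\mathrm{All}(L),\qquad \delta=\kappa\vee\neg\mathrm{Neu}(L),\qquad \mu=g(L,\lambda),$$

and put

$$Tu=\Sigma_\alpha\Big(\ [\kappa\,?\,H_\lambda L]\ \ [TL]\ \ [(\alpha\wedge\delta)\,?\,H_\mu u]\ \Big).\tag{6}$$

The terms $H_0u$ and $H_1u$ used here have already been defined in (5).

To verify (6), fix $x$. Write $Y=Y_\alpha(x)$, $w_y=[\![L]\!]_y$ and $w=\sum_{y\in Y}w_y$. Note that $Y$ is an initial segment of the points above $x$. By (3), the list in (6), evaluated at $y\in Y$, outputs the following positions of $w$ in increasing order:

* (i) the head of $w_y$, with bit $\lambda(y)$, provided $\kappa(y)$ holds;
* (ii) the tail of $w_y$, with its bits from $T(w_y)$;
* (iii) the head of the part of $w$ after $w_y$, with bit $\mu(y)$, provided $\delta(y)$ holds.

Call this set of positions $C_y$. We check three claims.

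*Claim 1: every position of $C_y$ is in the tail of $w$ and receives the correct bit.*

Suppose $\kappa(y)$ holds, and let $w'$ be the part of $w$ before $w_y$. Non-neutral summands occur arbitrarily close below $y$, so $w'$ is not neutral.

If $\lambda(y)$ holds, all summands sufficiently close below $y$ satisfy $\mathrm{All}$. A non-neutral one among them contains a $q$-letter, so $\mathrm{Sin}(w')$ holds. If $\lambda(y)$ fails, every position of $w'$ has a later position in $w'$ violating $p$, so $\mathrm{Sin}(w')$ fails. Thus $\mathrm{Sin}(w')=\lambda(y)$.

Now suppose only that $\delta(y)$ holds. Then $w'w_y$ is not neutral and $\mathrm{Sin}(w'w_y)=\mu(y)$. When $\kappa(y)$ holds, this follows from (1) and the previous paragraph. Otherwise $w_y$ is not neutral, and both sides equal $\mathrm{Sin}(w_y)$ by (1) and (2). Lemma 5 now proves the claim for (i), (ii) and (iii).

*Claim 2: if $y<y'$, $z\in C_y$ and $z'\in C_{y'}$, then $z<z'$.*

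By (i)–(iii), either $\kappa(y')$ holds, or $w_{y'}$ has a non-neutral letter before $z'$. In both cases a non-neutral letter lies after $w_y$ and strictly before $z'$. No non-neutral letter lies after $w_y$ and strictly before $z$. Hence $z<z'$.

*Claim 3: every position $z$ in the tail of $w$ belongs to some $C_y$.*

Let $z$ lie in $w_{y'}$. If $\kappa(y')$ holds, or $z$ is in the tail of $w_{y'}$, then $z\in C_{y'}$. Otherwise the set

$$Z=\{r\in(x,y'):w_r\text{ is not neutral}\}$$

is nonempty. It has an upper bound below $y'$, because $\kappa(y')$ fails. By Dedekind completeness, $y=\sup Z$ exists, and $x<y<y'$.

Either $y\in Z$ or $\kappa(y)$ holds, so $\delta(y)$ holds. All letters after $w_y$ and before $z$ are neutral. Hence $z\in C_y$ by (iii).

The three claims show that (6) outputs every position of the tail exactly once, in the correct order and with the correct bit. ∎

**Example.** In discrete time, let $u=\Sigma_\top(\top?\langle\rangle)$, which denotes the future of the current point. Call a non-neutral position a reset. Equation (6) says: at each future reset $y$, output the letters after $y$ up to and including the next reset (all of them if there is none), marked with the bit $q(y)$. That bit is the value of $p\,\mathsf S\,q$ at those letters. Each letter is output at the point where its Since value becomes known, so there is no need to look back.

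## 5. Proof of Theorem 1

List the temporal subformulas of $\varphi$ as $\theta_1,\dots,\theta_k$, with subformulas first. Each $\theta_j$ is $p_j\,\mathsf U\,q_j$ or $p_j\,\mathsf S\,q_j$, where $p_j,q_j$ are Boolean combinations of atoms and $\theta_1,\dots,\theta_{j-1}$.

For a tuple of formulas $\bar\chi$ and a bit vector $v$, write $[\bar\chi=v]$ for the conjunction stating that $\bar\chi$ has the truth values $v$.

**Proposition 8.** For each $j\le k$ and $v\in\{0,1\}^{j-1}$ there is a formula $G_{j,v}$ that agrees with $\theta_j$ wherever $[\theta_{<j}=v]$ holds. It is a Boolean combination of atoms and future formulas if $\theta_j$ is an Until, and of atoms and past formulas if $\theta_j$ is a Since. These formulas have total size $n2^{O(k)}$, and each has length $\ell2^{O(k^2)}$.

*Proof.* By reversing time, it suffices to construct $G_{j,v}$ when $\theta_j$ is an Until.

**Construction.** Let $M_j$ be the model $M$ with the values of $\theta_1,\dots,\theta_j$ appended to each letter. Put

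$$\sigma_j=\begin{cases}q_j\vee(p_j\wedge\theta_j)&\text{if $\theta_j$ is a Since,}\\ \bot&\text{if $\theta_j$ is an Until.}\end{cases}$$

For $s\in\{0,1\}^j$ we define a level-$j$ list $R_s$. At level $0$, take the list with the single entry $\top?\Sigma_\top(\top?\langle\rangle)$. For $s\in\{0,1\}^{j-1}$, apply Lemma 7 with $p=p_j$ and $q=q_j$, and put

$$R_{sb}=\begin{cases}(H_bR_s)(TR_s)&\text{if $\theta_j$ is a Since,}\\ V_bR_s&\text{if $\theta_j$ is an Until.}\end{cases}$$

We claim that if $s=(\sigma_1(x),\dots,\sigma_j(x))$, then $[\![R_s]\!]_x=(M_j)_{>x}$. This is clear for $j=0$. For the inductive step, let $w=(M_{j-1})_{>x}$ and $z>x$.

* If $\theta_j$ is an Until, then $\theta_j(z)=f(w_{>z},0)$. This is the bit appended by $V_0$.
* If $\theta_j$ is a Since, then $\sigma_j(x)=\mathrm{Sin}((M_{j-1})_{\le x})$. By (1), $\theta_j(z)=g(w_{<z},b)$ with $b=\sigma_j(x)$. This is the bit appended in $H_b(w)T(w)$.

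This proves the claim. For an Until $\theta_j$ we may therefore take

$$G_{j,v}=\bigvee_{s\in\{0,1\}^{j-1}}\big([\sigma_{<j}[v]=s]\wedge\mathrm{Unt}(R_s)\big).$$

Here the test uses $p_j,q_j$, and $\sigma_i[v]$ is the propositional formula obtained by replacing $\theta_{<j}$ by $v$.

Every entry of $R_s$ is a sum guarded by a future formula. This holds at level $0$, and (4) preserves it, because the tests of sums are future formulas and the operations send sums to sums. Thus $\mathrm{Unt}(R_s)$ is a future formula, as required.

**Size.** There are two terms at level $0$. Each term $t$ gives at most three terms at the next level: either $V_0t,V_1t$, or $H_0t,H_1t,Tt$. By (4)–(6), all subterms of these new terms are also of this form. So there are at most $2\cdot3^j$ terms at level $j$.

A list of width $m$ gives lists of width at most $5m+2$. So all level-$j$ lists, including the $2^j$ lists $R_s$, have width at most $7^j$.

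For each term and list, the tests and new guards require a number of new connectives polynomial in the width. Old guards are shared. Finally, the propositional formulas $p_j[v],q_j[v],\sigma_j[v]$ have total size $n2^{O(k)}$. The total size is therefore $n2^{O(k)}$, and the construction takes time polynomial in this bound.

**Depth and length.** Define the *height* of a formula by counting one for each $\neg$, $\mathsf U$, $K^-$, and each conjunction or disjunction of any arity. The constants and the propositional formulas just listed have height $0$. Define the *weight* of an expression by

$$\mathrm{wt}\langle v\rangle=0,\qquad \mathrm{wt}(L)=\max_i\max(\mathrm{height}\,\gamma_i,\ \mathrm{wt}\,t_i),$$

$$\mathrm{wt}(\Sigma_\alpha L)=10+\max(\mathrm{height}\,\alpha,\ \mathrm{wt}\,L),$$

with weight $0$ for the empty list.

Induction on the formulas of Lemma 6 gives the following bounds on the heights of tests.

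| Expression $e$ | All, Neu | Unt, Sin |
|---|---|---|
| letter | $2$ | $0$ |
| list | $\mathrm{wt}\,e+4$ | $\mathrm{wt}\,e+6$ |
| sum | $\mathrm{wt}\,e-3$ | $\mathrm{wt}\,e$ |

Hence there is an absolute constant $C$ such that the outermost guards produced by (4)–(6) from an expression $e$ and a bit $b$ have height at most $\mathrm{wt}\,e+C$. We claim that

$$\mathrm{wt}(V_bt),\ \mathrm{wt}(H_bt)\le\mathrm{wt}\,t+C+10,\qquad \mathrm{wt}(Tt)\le\mathrm{wt}\,t+C+20.$$

This is clear for letters. Each immediate subterm $t_i$ of a sum $u$ has weight at most $\mathrm{wt}\,u-10$. By induction, $V_bt_i$ and $H_bt_i$ have weight at most $\mathrm{wt}\,u+C$, which gives the first bound for $u$. The remaining immediate subterms of $Tu$ are the $Tt_i$ and the $H_bu$. They have weight at most $\mathrm{wt}\,u+C+10$, which gives the second bound.

Thus each level adds only a constant to the weight of $R_s$, and $G_{j,v}$ has height $O(k)$. All its connectives have arity $2^{O(k)}$, and its height-$0$ formulas have length $O(\ell)$. Its length is therefore $\ell2^{O(k^2)}$. ∎

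To finish the proof of Theorem 1, define successively

$$\hat\theta_j=\bigvee_{v\in\{0,1\}^{j-1}}\big([\hat\theta_{<j}=v]\wedge G_{j,v}\big).$$

By induction, $\hat\theta_j$ is separated and equivalent to $\theta_j$. The required formula is

$$\bigvee_{v\in\{0,1\}^k}\big([\hat\theta_{\le k}=v]\wedge\varphi[v]\big).$$

This adds size $n2^{O(k)}$ and $O(k)$ Boolean layers of arity $2^{O(k)}$. All the stated bounds follow. ∎

## 6. Proof of Theorem 2

A formula of size $O(n)$ has length $2^{O(n)}$. So Theorem 1 and Proposition 8, applied to such a formula, give size $2^{O(n)}$ and length $2^{O(n^2)}$.

**(a)** Separate $\varphi$. At the first position, each outermost Since formula is false, so replace it by $\bot$. Inside an Until formula, $K^-$ is evaluated only at positions with an immediate predecessor, where it is false. Replace those subformulas by $\bot$ too.

**(b)** Let $\varphi_0=\varphi\wedge\neg\Diamond^-\top$ and $\chi=\varphi_0\vee\Diamond^-\varphi_0$. At any position, $\chi$ says that $\varphi$ holds at the first position. Apply the mirror image of (a) to $\chi$.

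**(c)** We express $\varphi$ through properties of finite prefixes and then apply (b). For future-only formulas, a translation into such prefix properties is also the subject of [19].

For each Until index $j$, put $\rho_j=\neg p_j\vee q_j$. Let $Z$ be a set of Until indices. Given an $\omega$-word $w$, call $Z$ *right at $j$* if

$$j\in Z\iff \rho_j\text{ holds only finitely often in }w.$$

We define formulas $\theta'_j$, $O_j$ and $E_j$, depending on $Z$, to be evaluated in finite prefixes. A prime on a Boolean combination means that each $\theta_i$ is replaced by $\theta'_i$. Put $O_0=\top$.

* For a Since index, put $\theta'_j=p'_j\,\mathsf S\,q'_j$ and $O_j=O_{j-1}$.
* For an Until index, put $\theta'_j=p'_j\,\mathsf U\,(q'_j\wedge O_{j-1})$ and $E_j=\rho'_j\wedge O_{j-1}$. Put $O_j=O_{j-1}$ if $j\in Z$, and $O_j=\Diamond E_j$ otherwise.

Let $O_j^y$ and $E_j^y$ be the sets of positions where these formulas hold in the finite word $w[0..y]$.

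*Claim.* Suppose $Z$ is right at all Until indices up to $j$. For all sufficiently large $y$, the sets $O_j^y$ are initial segments, are nondecreasing in $y$, and together exhaust $\mathbb N$. On $O_j^y$, the value of $\theta'_i$ in $w[0..y]$ equals that of $\theta_i$ in $w$, for every $i\le j$.

We use induction on $j$. The base case and the Since case are immediate. In the Until case, the induction hypothesis gives, for large $y$,

$$E_j^y=\{z\in O_{j-1}^y:\rho_j\text{ holds at $z$ in }w\}.\tag{7}$$

It also shows that, at a position of $O_{j-1}^y$, the formula $\theta'_j$ holds exactly when $\theta_j$ has a witness in $O_{j-1}^y$.

If $j\in Z$, then for large $y$ this segment contains every $q_j$-position, and the claim follows. If $j\notin Z$, then $O_j^y$ consists of the positions before $\max E_j^y$, and this maximum is eventually nondecreasing and unbounded. For $z\in O_j^y$, the value of $\theta_j$ is decided at the first $\rho_j$-position after $z$, which lies in $O_{j-1}^y$. This proves the claim.

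Equation (7) needs $Z$ to be right only below $j$. Under that assumption, $\rho_j$ holds infinitely often exactly when $E_j^y\not\subseteq E_j^{y-1}$ for infinitely many $y$.

The condition $E_j^y\not\subseteq E_j^{y-1}$ is expressed on $w[0..y]$ by a formula of size $O(n)$. Indeed, obtain $E_j^-$ by conjoining $\Diamond\top$ to $E_j$ and to the right argument of each of its Until operators. In $w[0..y]$, the formula $E_j^-$ defines $E_j^{y-1}$. So we need only say that some position satisfies $E_j\wedge\neg E_j^-$. Let $\nu_j$ be the $\mathsf S$-only translation of this statement given by (b).

Then $w$ satisfies $\varphi$ exactly when it satisfies

$$\bigvee_Z\Big(\Diamond\Box(\varphi')^\triangleleft\ \wedge\ \bigwedge_{j\in Z}\Diamond\Box\neg\nu_j\ \wedge\ \bigwedge_{j\notin Z}\Box\Diamond\nu_j\Big),$$

where $j$ ranges over Until indices and $\varphi',\nu_j$ depend on $Z$. By induction on $j$, the conditions on the $\nu_j$ hold exactly for the set $Z$ that is right everywhere. For this $Z$, the claim shows that $\varphi'$ has the correct value at position $0$ in all sufficiently long prefixes.

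Merge the conjuncts using

$$\Diamond\Box\alpha\wedge\Diamond\Box\beta\equiv\Diamond\Box(\alpha\wedge\beta),\qquad \Box\Diamond\alpha\wedge\Box\Diamond\beta\equiv\Box\Diamond\big(\beta\wedge(\neg\beta\,\mathsf S\,\alpha)\big).$$

This gives at most $2^k$ disjuncts of the form $\Diamond\Box\alpha\wedge\Box\Diamond\beta$, within the stated bounds. Apply the construction to $\neg\varphi$ and negate the result.

**(d)** Safety means that an $\omega$-word satisfies $\varphi$ whenever each of its nonempty prefixes extends to a word satisfying $\varphi$.

Apply Proposition 8 to the formula $\chi$ from (b). Call a pair $(a,v)$ *good* if, at some position of some $\omega$-word satisfying $\varphi$, the letter is $a$ and the temporal subformulas of $\chi$ have values $v$. There are $2^{O(n)}$ pairs. Goodness is an LTL satisfiability question, decidable in time $2^{O(n)}$. Put

$$\alpha=\bigvee_{(a,v)\text{ good}}\Big([\text{the letter is }a]\wedge\bigwedge_{j\text{ a Since index}}(G_{j,v_{<j}}\leftrightarrow v_j)\Big).$$

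Replacing its $K^+$ subformulas by $\bot$, as in (a), makes $\alpha$ $\mathsf S$-only. It holds everywhere in every word satisfying $\varphi$.

Conversely, suppose $\alpha$ holds at position $y$ of $w$ through a pair $(a,v)$. Let this pair occur at position $y'$ of a word $w'$ satisfying $\varphi$. Consider the word $w[0..y]\,w'_{>y'}$.

In this word, $\theta_j(y)=v_j$ for all $j$, by induction on $j$. For a Since index, $G_{j,v_{<j}}$ has the value it has in $w$ at $y$. For an Until index, it has the value it has in $w'$ at $y'$. In both cases that value is $v_j$.

Hence $\chi$ holds at $y$, so $w[0..y]$ extends to a word satisfying $\varphi$. If $\alpha$ holds everywhere in $w$, safety now implies that $w$ satisfies $\varphi$. ∎

## 7. Proof of Theorem 3

For $a>0$ we have

$$\alpha\,\mathsf U_{(a,\infty)}\,\beta\equiv\Box_{(0,a]}\alpha\wedge X^a(\alpha\,\mathsf U\,\beta).$$

For $[a,\infty)$, add the disjunct $\alpha\,\mathsf U_{\{a\}}\,\beta$. With a linear increase in size, we may thus assume that the only unbounded operators are plain $\mathsf U$ and $\mathsf S$.

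List the subformulas headed by unbounded operators as $\theta_1,\dots,\theta_k$, with subformulas first, and call their arguments $p_j,q_j$. Put $\varepsilon_j=1$ for an Until and $\varepsilon_j=-1$ for a Since. Let $c$ be the least positive integer at least the sum of the right endpoints of all bounded operators.

For any integer $D\ge c$, define

$$D_j=4^{k-j}D,\qquad \eta_j=X^{\varepsilon_jD_j}\theta_j.$$

For a bit vector $b$ and a subformula $\psi$, define a bounded formula $\psi^b$ by recursively replacing each unbounded Until $\theta_j$ by

$$\theta_j^b=(p_j^b\,\mathsf U_{(0,2D_j]}\,q_j^b)\vee(b_j\wedge\Box_{(0,2D_j]}\,p_j^b),$$

and each unbounded Since by the mirror image. The size of $\psi^b$ is linear in that of $\psi$. The formula $\theta_j^b$ uses only $b_1,\dots,b_j$. This is the overlapping-window idea of [12, Proposition 8], applied to all operators at once.

**Lemma 9.** If $b_i=\eta_i(x)$ for all $i<j$, then $p_j^b,q_j^b$ agree with $p_j,q_j$ on $[x-3D_j,x+3D_j]$. If also $b_j=\eta_j(x)$, then $\theta_j^b$ agrees with $\theta_j$ on $[x-D_j,x+D_j]$.

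*Proof.* By induction, each $\theta_i^b$ with $i<j$ is correct within distance $D_i\ge3D_j+c$ of $x$. The values of $p_j,q_j$ at a point depend only on the atoms and these $\theta_i$ within distance $c$. This proves the first statement.

For the second, suppose by symmetry that $\theta_j$ is an Until. Let $|z-x|\le D_j$, so that $z\le x+D_j\le z+2D_j\le x+3D_j$.

A witness for $\theta_j(z)$ at distance at most $2D_j$ gives the first disjunct of $\theta_j^b$. A more distant witness also witnesses $\theta_j(x+D_j)$, and gives the second disjunct.

Conversely, the first disjunct implies $\theta_j(z)$. The second gives $p_j$ on $(z,x+D_j]$ together with $\theta_j(x+D_j)$, so it also implies $\theta_j(z)$. ∎

Since $c\le D_j$ for every $j$, it follows that

$$\varphi\equiv\bigvee_{b\in\{0,1\}^k}\big([\eta_{\le k}=b]\wedge\varphi^b\big).\tag{8}$$

We use Lemma 9 twice.

**Step 1: remove unbounded operators from the scope of bounded ones.** Take $D=c$ and write $d_j=\varepsilon_jD_j$. Shifts commute with $\mathsf U$ and $\mathsf S$. So $\eta_j$ is equivalent to the operator of $\theta_j$ applied to $X^{d_j}p_j$ and $X^{d_j}q_j$. By Lemma 9,

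$$X^{d_j}p_j\equiv\bigvee_{b\in\{0,1\}^{j-1}}\big([\eta_{<j}=b]\wedge X^{d_j}p_j^b\big),$$

and likewise for $q_j$.

Substitute these equivalences successively into (8), with sharing. The result has size $n2^{O(k)}$. It still has at most $k$ distinct subformulas headed by unbounded operators, and none lies under a bounded operator.

**Step 2: separate.** Rename the result $\varphi$, and let $\theta_j$ and $c$ refer to it. Treat its maximal bounded subformulas as atoms and apply Proposition 8.

Over $\mathbb R$, we have $K^-\alpha\equiv\neg(\neg\alpha\,\mathsf S_{(0,1)}\top)$, and similarly for $K^+$. With these replacements, $G_{j,v}$ has finite past reach when $\theta_j$ is an Until, and finite future reach when it is a Since.

Choose the least integer $D\ge c$ for which $D-1$ exceeds all these finite reaches. Define $\eta_j$, $d_j$ and $\psi^b$ afresh using this $D$. Lemma 9 and Proposition 8 give

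$$\eta_j\equiv\bigvee_{b,v\in\{0,1\}^{j-1}}\Big([\eta_{<j}=b]\ \wedge\ X^{d_j}[\theta^b_{<j}=v]\ \wedge\ X^{d_j}G_{j,v}\Big).$$

Indeed, the first conjunct fixes $b$. The second then forces $v$ to be the true values of $\theta_{<j}$ at $x+d_j$. The third gives the value of $\theta_j$ there.

The second conjunct is bounded, and the third has one of the two permitted distant forms. By induction on $j$, each $\eta_j$ has a metrically separated equivalent. By (8), so does $\varphi$.

Each step multiplies the size by $2^{O(k)}$. Every finite reach is at most the size of the formula times its largest finite constant. Hence all new constants are integers at most $B\,2^{O(n)}$. ∎

## 8. Proof of Theorem 4

For $m\geq1$, consider the following formula of length $O(m)$:

$$\varphi_m=\Diamond\Big(r\wedge\bigwedge_{i=1}^m\big((a_i\wedge\Diamond^-e_i^1)\vee(\neg a_i\wedge\Diamond^-e_i^0)\big)\Big).$$

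Encode a *query* $u\in\{0,1\}^m$ by one point labelled $\{e_i^{u_i}:i\le m\}$. Encode a set $\mathcal F\subseteq\{0,1\}^m$ by a *table* of $2^m$ fixed points, one for each vector $v$. The point for $v$ has label $\{r\}\cup\{a_i:v_i=1\}$ if $v\in\mathcal F$. All other labels are empty.

If the query is at or before $x$ and the table is after $x$, then $\varphi_m$ holds at $x$ exactly when $u\in\mathcal F$. Any two of the $2^{2^m}$ tables are distinguished by some query.

**Separation.** Place the query strictly before $x$. In a separated equivalent, the values of the future components depend only on $\mathcal F$, and those of the other components depend only on $u$. Distinct tables must therefore give distinct vectors of values to the future components. So there are at least $2^m$ such components.

For metric separation, place the query and the table beyond the reach of all bounded components. The same argument then applies to the distant-future components.

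**Theorem 2(a).** Put the query at position $0$. The value of a $\mathsf U$-only formula there is determined by the first letter and the values of its subformulas at position $1$. These values must distinguish all tables, so there are at least $2^m$ subformulas.

**Theorem 2(b)–(d).** Let $\psi_m$ be $\varphi_m$ with $\Diamond$ in place of $\Diamond^-$. Use words consisting of an empty letter, the table and the query, followed by empty letters in the infinite case.

The values of all $\mathsf S$-only subformulas at the end of the table, together with the later letters, determine all their later values. In (b) and (c), they must therefore distinguish all tables.

For (d), use the safety formula $\neg\psi_m$. The prefix ending with the table always extends to a word satisfying $\neg\psi_m$. So the translated formula holds throughout that prefix, and the same argument applies. In each case there are at least $2^m$ subformulas. ∎

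## 9. Remaining questions

The size bounds are tight up to the constant in the exponent. For length without sharing, the cost of separation is also singly exponential, but the exponent is only determined to lie between $\Omega(n)$ and $O(n^2)$.

Dedekind completeness is used once, in Claim 3 of Lemma 7. We have not treated orders with gaps, where expressive completeness requires the Stavi connectives.
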